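\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\curl}{curl}
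\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\renewcommand{\epsilon}{\varepsilon}

\title[Non-minimal Yang--Mills--Higgs fields on $\R^3$]{Compactness of non-minimal Yang--Mills--Higgs fields and the large data gradient flow on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $\SU(2)$ Yang--Mills--Higgs energy on $\R^3$, without Higgs potential, above its Bogomolny minimum.

We first show that, unlike monopoles, the non-minimal critical points of bounded energy form a compact set modulo gauge transformations and translations. We deduce that only finitely many critical values lie below any given bound.

We then describe the gradient flow for data of arbitrary finite energy. Either the energy decreases to the Bogomolny bound, or the flow subconverges modulo translations, with no loss of energy or charge, to non-minimal critical points. In particular, the flow never pulls a monopole and an antimonopole infinitely far apart.
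\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

The minimizers of the $\SU(2)$ Yang--Mills--Higgs energy on $\R^3$ are the magnetic monopoles, and their moduli spaces are known in great detail \cite{JT,Don,AH}. Taubes \cite{T82,T85} discovered that there are also infinitely many non-minimal critical points. Much less is known about these. As Parise, Pigati and Stern point out \cite{PPS}, there is no reason for their energies to be multiples of the energy of a monopole, and this is an obstacle to integrality in the large mass limit.

For the Yang--Mills energy of a closed $3$-manifold the picture is simple. Critical points of bounded energy form a compact set, the critical values are discrete, and the gradient flow converges \cite{Rade}. On $\R^3$ a configuration may break into pieces which drift apart, and monopoles of charge two already do so. This raises two questions which, to our knowledge, have remained open.
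\begin{enumerate}
\item Is the set of critical values on $\R^3$ discrete?
\item Hassell \cite{Has} studied the gradient flow near the minimum of the energy. What does it do for large data? Can it lose energy at infinity, or break into pieces whose total energy is not a critical value for the original charge?
\end{enumerate}
This article answers both.

\subsection{Summary}

We consider smooth pairs $u=(A,\Phi)$, where $A$ is a connection on the trivial $\SU(2)$-bundle over $\R^3$ and $\Phi:\R^3\to\su(2)$. Let $D$ be the covariant derivative and $B=\ast F_A$ the magnetic field. The \emph{energy} is
\begin{equation}
E(u)=\int_{\R^3}e,\qquad e=\tfrac12\left(|B|^2+|D\Phi|^2\right).
\end{equation}
If $E(u)<\infty$, then the inequalities of Kato and Sobolev give a unique $m\geqslant0$, the \emph{mass}, with $|\Phi|-m\in L^6$. A positive mass can be scaled to $1$, and \emph{all pairs below have finite energy and mass one}. The \emph{charge}
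\[
k(u)=\frac1{4\pi}\int_{\R^3}\langle B,D\Phi\rangle
\]
is an integer \cite{Gro}. With $v^\pm=B\pm D\Phi$ we have
\begin{equation}\label{eq:Bog}
\|v^\pm\|_{L^2}^2=2E(u)\pm8\pi k(u).
\end{equation}
Hence $E\geqslant4\pi|k|$, with equality exactly when $v^-=0$ or $v^+=0$. Such pairs are called \emph{monopoles}, and all other critical points are called \emph{non-minimal}.

The negative $L^2$-gradient of $E$ is
\[
\tau(u)=\left(-d_A^*F_A-[\Phi,D\Phi],\,-D^*D\Phi\right).
\]
By a \emph{flow} we mean a smooth solution of
\begin{equation}\label{eq:flow}
\partial_tu=\tau(u)
\end{equation}
on $\R^3\times[0,\infty)$ for which $E$ and $\sup e$ are bounded on bounded time intervals. Its charge is constant and its energy decreases to a limit $E_\infty$. Existence is standard when $B$, $D\Phi$ and all their covariant derivatives are initially in $L^2$: DeTurck's trick gives a solution for a short time, and Lemma \ref{lem:apriori} excludes blow-up. Our results apply to every flow, however it is obtained.

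We say that $u_n$ \emph{converges strongly} to $u$ if $u_n\to u$ in $C^\infty_\loc$ after gauge transformations and $E(u_n)\to E(u)$. Then $k(u_n)=k(u)$ for large $n$.

\subsection*{Main results}

\begin{Mtheorem}[Compactness of non-minimal critical points]\label{thm:compact}
For every $\Lambda>0$ there is $C>0$ such that each non-minimal critical point with $E\leqslant\Lambda$ satisfies, after a translation,
\[
|B|+|D\Phi|\leqslant C(1+|x|)^{-2},\qquad |[\Phi,B]|+|[\Phi,D\Phi]|\leqslant Ce^{-|x|/C}.
\]
Every sequence of such critical points has a subsequence which, after translations, converges strongly to a non-minimal critical point.
\end{Mtheorem}

Together with the analyticity of the energy, this settles the first question.

\begin{Mtheorem}[Discreteness of the energy spectrum]\label{thm:discrete}
For every $\Lambda>0$, the energy has only finitely many critical values in $[0,\Lambda]$.
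\end{Mtheorem}

The next result settles the second question. Replacing $\Phi$ by $-\Phi$ changes the sign of the charge, so we take $k\geqslant0$.

\begin{Mtheorem}[Long time behavior of the flow]\label{thm:flow}
Let $u(t)$ be a flow of charge $k\geqslant0$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] $E_\infty=4\pi k$, and $v^-(t)\to0$ in $L^2\cap L^\infty$. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ decomposes, in the sense of Lemma \ref{lem:profiles}, into monopoles of positive charges with sum $k$. If moreover $v^-(0)\in L^p$ for some $p\in[1,\frac32)$, then $u(t)$ itself converges, uniformly and in $C^\infty_\loc$, to a monopole of charge $k$.
\item[(b)] $E_\infty>4\pi k$, and there are points $x(t)\in\R^3$ with the following property. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)(\,\cdot+x(t_n))$ converges strongly to a non-minimal critical point of charge $k$ and energy $E_\infty$.
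\end{enumerate}
\end{Mtheorem}

This identifies the optimal energy threshold for relaxation to monopoles.

\begin{corollary}[Sharp threshold]
Let $E_k\in[4\pi k,\infty]$ be the infimum of the energies of the non-minimal critical points of charge $k\geqslant0$. Then $E_k>4\pi k$, and alternative (a) holds for every flow of charge $k$ with $E(u(0))<E_k$. If $E_k$ is finite, then it is attained, and so (a) fails for a stationary flow of energy $E_k$.
\end{corollary}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item Main Theorem \ref{thm:compact} is false for monopoles of charge $k\geqslant2$. It is also false for the group $\SU(2)\times\SU(2)$, where the two factors can be translated independently.
\item The $L^p$ hypothesis in (a) holds whenever the initial pair solves $B=D\Phi$ outside a compact set.
\item In (b) we do not prove that the limit is independent of the subsequence, or that $x(t)$ converges.
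\end{itemize}
\end{remark}

\subsection*{Comparison with previous work}

The mechanism behind all three theorems is that distant clusters never repel. Manton \cite{Man} found that there is no force between two monopoles, while a monopole and an antimonopole attract. Taubes \cite{T82,T85} used the attraction between clusters to prevent suitable min-max sequences from splitting. Main Theorem \ref{thm:compact} is close in spirit to his work, but it concerns all critical points and its proof is not variational. The flow on $\R^3$ was also studied by Kozono, Maeda and Naito \cite{KMN}, whose subject is long time existence and the behavior on the sphere at infinity. For a positive Higgs potential, an energy gap and a bubble decomposition are proved in \cite{CFL}.

Several of our tools are adapted from earlier work. The splitting of the curvature into a transverse part, which decays exponentially, and a longitudinal part, which is controlled by the Green's function, goes back to \cite[Chapter IV]{JT}. It was developed for $\mathrm G_2$-monopoles, together with weighted estimates of Agmon type, in \cite{FNO}, and for asymptotically conical $3$-manifolds in \cite{Fad}. Testing the stress tensor against functions that are affine near the singularities is a device from Ginzburg--Landau vortex dynamics \cite{JS,BOS}. The use of analyticity follows \L ojasiewicz and Simon \cite{Loj,Sim}, in a Hilbert space used by Taubes and Floer \cite{T85,Flo}.

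The main new ingredient is the virial inequality of Proposition \ref{prop:virial}. It holds for clusters of arbitrary internal structure, and its error term is a multiple of $\|\tau\|_{L^2}^2$, which is integrable along the flow.

\subsection*{Organization}

Section \ref{sec:prelim} collects identities and a priori estimates. Section \ref{sec:abel} shows that an almost critical pair is close to a Coulomb field away from a bounded number of balls. Section \ref{sec:virial} proves the virial inequality and Main Theorem \ref{thm:compact}. Main Theorems \ref{thm:discrete} and \ref{thm:flow} are proved in Sections \ref{sec:discrete} and \ref{sec:flow}, and the latter uses the former.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We identify $\su(2)$ with Euclidean $\R^3$, so that the bracket is the cross product. Latin tensor indices run from $1$ to $3$, Greek ones from $1$ to $4$, and repeated tensor indices are summed. We regard $u$ as a translation invariant connection on $\R^4$ with $A_4=\Phi$. Thus
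\[
D_4=[\Phi,\cdot\,],\qquad F_{ij}=\epsilon_{ijk}B_k,\qquad F_{i4}=D_i\Phi,\qquad \tau_\nu=D_\mu F_{\mu\nu},\qquad |F|^2=2e.
\]
We write $D=(D_1,D_2,D_3)$, $\bD=(D_1,\dots,D_4)$ and $\Delta=\partial_i\partial_i$. We set
\[
g(u)=\|\tau(u)\|_{L^2},\qquad c(u)=\frac{E(u)}{4\pi},\qquad q^\pm(u)=\frac{c(u)\pm k(u)}2\geqslant0.
\]
Where $\Phi\neq0$, the superscript $\perp$ denotes the projection of $\su(2)$ onto the plane orthogonal to $\Phi$. Balls are written $\B_r(x)$, with $\B_r=\B_r(0)$, and $G=(4\pi|x|)^{-1}$.

We fix an energy bound $\Lambda$. Unless stated otherwise, the implicit constant in $\lesssim$ depends only on $\Lambda$.

\subsection{Weitzenb\"ock formulas and the stress tensor}

The stress tensor of a pair is
\begin{equation}\label{eq:T}
T_{ij}=\langle F_{i\lambda},F_{j\lambda}\rangle-e\delta_{ij}=S_{ij}(D\Phi)-S_{ij}(B),\qquad S_{ij}(W)=\langle W_i,W_j\rangle-\tfrac12|W|^2\delta_{ij}.
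\end{equation}

\begin{lemma}
Every pair satisfies
\begin{align}
D_\lambda D_\lambda F_{\mu\nu}&=D_\mu\tau_\nu-D_\nu\tau_\mu+2[F_{\lambda\mu},F_{\lambda\nu}],\label{eq:Weitz}\\
\partial_iT_{ij}&=\langle F_{j\nu},\tau_\nu\rangle.\label{eq:divT}
\end{align}
Every solution of \eqref{eq:flow} satisfies
\begin{gather}
\partial_te+|\tau|^2=\partial_j\langle F_{j\nu},\tau_\nu\rangle=\partial_i\partial_jT_{ij},\label{eq:local}\\
(\partial_t-D_\lambda D_\lambda)v^\pm_i=-\epsilon_{ijk}[v^\pm_j,v^\pm_k],\qquad
(\partial_t-D_\lambda D_\lambda)\tau_\nu=2[\tau_\mu,F_{\mu\nu}].\label{eq:evol}
\end{gather}
\end{lemma}

\begin{proof}
The Bianchi identity reads $D_\lambda F_{\mu\nu}=D_\mu F_{\lambda\nu}-D_\nu F_{\lambda\mu}$. Applying $D_\lambda$ gives \eqref{eq:Weitz}, and pairing with $F_{\mu\nu}$ gives \eqref{eq:divT}. Along \eqref{eq:flow} we have $\partial_tF_{\mu\nu}=D_\mu\tau_\nu-D_\nu\tau_\mu$. This gives \eqref{eq:local}, and it turns \eqref{eq:Weitz} into an evolution equation whose self-dual and anti-self-dual parts are the equations for $v^\pm$. The last equation follows by differentiating $\tau_\nu=D_\mu F_{\mu\nu}$ and using $D_\mu\tau_\mu=0$.
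\end{proof}

By Kato's inequality, \eqref{eq:evol} implies the weak inequalities
\begin{equation}\label{eq:sub}
(\partial_t-\Delta)|w|\leqslant C|F||w|\qquad\text{for }w=F,\ v^\pm,\ \tau.
\end{equation}

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
There are constants $C_j=C_j(\Lambda)$ such that every solution of \eqref{eq:flow} on $\R^3\times[t-1,t]$ with $E\leqslant\Lambda$ satisfies $|\bD^jF|\leqslant C_j$ at time $t$, for all $j\geqslant0$.
\end{lemma}

\begin{proof}
Take a backward parabolic cylinder of radius $\frac12$ whose top lies at a time in $[t-\frac12,t]$, and let $d$ be the parabolic distance to the center of the top. Let $M$ be the value of $|F|$ at a maximum point of $(\frac12-d)^2|F|$ on the cylinder. If the maximum exceeds $4$, then $|F|\leqslant4M$ on the backward cylinder of radius $M^{-1/2}$ at that point. The mean value inequality for \eqref{eq:sub} then gives $M^2\leqslant CM^{3/2}\Lambda$. In either case $|F|\lesssim1$ on $\R^3\times[t-\frac12,t]$. The other bounds are the interior derivative estimates for the Yang--Mills flow with bounded curvature \cite{Wei}, applied on $\R^4$.
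\end{proof}

Let $\cC_\Lambda$ be the set of pairs with $E\leqslant\Lambda$ and $|\bD^jF|\leqslant C_j$ for all $j$. It contains all critical points with $E\leqslant\Lambda$. For $u\in\cC_\Lambda$ the functions $|\Phi|$ and $|F|$ are uniformly Lipschitz and $\||\Phi|-1\|_{L^6}\lesssim1$. So $|\Phi|\to1$ and $|F|\to0$ at infinity, and
\begin{equation}\label{eq:Phi}
|\Phi|\lesssim1,\qquad\Vol\{|\Phi|\leqslant\tfrac34\}\lesssim1.
\end{equation}
In the radial gauge, the bounds on $F$ control all derivatives of $u$ on each ball. Hence every sequence in $\cC_\Lambda$ subconverges in $C^\infty_\loc$, modulo gauge, to an element of $\cC_\Lambda$.

\begin{lemma}\label{lem:basic}
Let $u(t)$ be a flow with $E(u(0))\leqslant\Lambda$, and write $g(t)=g(u(t))$. Then the mass and the charge are constant, $E(u(s))-E(u(t))=\int_s^tg^2$, and $u(t)\in\cC_\Lambda$ for $t\geqslant1$. As $t\to\infty$, we have $g(t)\to0$ and $\|\partial_tF\|_{L^\infty}\to0$.
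\end{lemma}

\begin{proof}
For a cutoff function $\chi$, \eqref{eq:local} gives
\begin{equation}\label{eq:cutoff}
\frac d{dt}\int\chi^2e\leqslant-\frac12\int\chi^2|\tau|^2+C\|d\chi\|_{L^\infty}^2E.
\end{equation}
So $\tau\in L^2(\R^3\times[0,t])$, and \eqref{eq:local} can be integrated over $\R^3\times[s,t]$. This gives the energy identity, and \eqref{eq:cutoff} extends to bounded Lipschitz $\chi$. The charge is constant because $\partial_t\langle B,D\Phi\rangle$ is the divergence of an expression bilinear in $F$ and $\tau$. The mass is constant because $\Phi(t)-\Phi(0)\in L^2$. By \eqref{eq:sub} and the maximum principle, $g(t)\lesssim g(s)$ for $1\leqslant t-1\leqslant s\leqslant t$. As $g^2$ is integrable, $g(t)\to0$. Interpolation with Lemma \ref{lem:apriori} then gives $\|\bD\tau\|_{L^\infty}\to0$.
\end{proof}

\subsection{A gap lemma}

\begin{lemma}\label{lem:gap}
There is $\delta_0=\delta_0(\Lambda)>0$ such that the following hold for $v=v^+$ and for $v=v^-$.
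\begin{enumerate}
\item[(i)] A solution of \eqref{eq:flow} with $|v|\leqslant\delta_0$ satisfies $(\partial_t-\Delta)|v|\leqslant C|v|^2\one_{\{|\Phi|<1/2\}}$.
\item[(ii)] A critical point in $\cC_\Lambda$ with $|v|\leqslant\delta_0$ has $v=0$.
\end{enumerate}
Consequently, a critical point in $\cC_\Lambda$ with $F\not\equiv0$ has $\sup|F|\geqslant\delta_0/2$, and a non-minimal one has $q^+\gtrsim1$ and $q^-\gtrsim1$.
\end{lemma}

\begin{proof}
By \eqref{eq:evol},
\[
\tfrac12(\partial_t-\Delta)|v|^2+|Dv|^2+|[\Phi,v]|^2=-6\langle v_1,[v_2,v_3]\rangle.
\]
Where $|\Phi|\geqslant\frac12$, the right hand side is at most $C|v||v^\perp|^2$, which is at most $|[\Phi,v]|^2$ if $\delta_0$ is small. This proves (i). For a critical point, (i), the maximum principle and \eqref{eq:Phi} give
\[
|v|\leqslant C\|v\|_{L^\infty}^2\,G*\one_{\{|\Phi|<1/2\}}\lesssim\|v\|_{L^\infty}^2,
\]
and (ii) follows after decreasing $\delta_0$. The last claims follow from $|v|\leqslant\sqrt2|F|$, the Lipschitz bound on $|v|$ and \eqref{eq:Bog}.
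\end{proof}

\section{Abelianization away from the core}\label{sec:abel}

This section concerns pairs $u\in\cC_\Lambda$ with $g=g(u)\leqslant1$. The estimates do not depend on how the energy is spread out in space, and they keep track of the dependence on $g$.

\subsection{The core}

For a constant $\delta\in(0,\delta_0/4]$, define the \emph{core} of $u$ and the distance to it by
\[
Z(u)=\{|F|\geqslant\delta\},\qquad\rho=\dist(\,\cdot\,,Z(u)),
\]
with $\rho=\infty$ if the core is empty. By \eqref{eq:Phi} there is $R_0=R_0(\Lambda)\geqslant1$ such that every ball of radius $R_0$ contains a point with $|\Phi|>\frac34$. Interpolation gives $|DF|\lesssim\delta^{1/2}$ where $\rho\geqslant1$. We can therefore fix $\delta=\delta(\Lambda)$ so that
\begin{equation}\label{eq:offcore}
|\Phi|\geqslant\tfrac12\quad\text{and}\quad|F|+|DF|\leqslant\epsilon_1\qquad\text{on }\{\rho\geqslant R_0\},
\end{equation}
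where $\epsilon_1$ is a small universal constant determined in the next proof. Since $|F|$ is Lipschitz, there is $e_0=e_0(\Lambda)>0$ with
\begin{equation}\label{eq:e0}
\int_{\B_1(x)}e\geqslant e_0\qquad\text{for all }x\in Z(u).
\end{equation}
So $Z(u)$ is covered by at most $\Lambda/e_0$ balls of radius $2$ with centers in $Z(u)$.

Fix a smooth positive function $\nu_0$ on $[0,\infty)$, constant near $0$, with $\nu_0(r)=r$ for $r\geqslant\frac12$. Set $\Psi=\Phi/\nu_0(|\Phi|)$. Then $|D\Psi|\leqslant C|F|$ everywhere. Where $|\Phi|\geqslant\frac12$, we have $|\Psi|=1$ and $D\Psi=(D\Phi)^\perp/|\Phi|$.

\subsection{Decay of the transverse components}

\begin{lemma}\label{lem:transverse}
There is a universal $\kappa>0$ such that
\[
\int_{\{\rho\geqslant R_0+1\}}\min(e^{2\kappa\rho},g^{-2})\left(|F^\perp|^2+|(DF)^\perp|^2\right)\lesssim1.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be Lipschitz with compact support in $\{\rho\geqslant R_0\}$. Pairing \eqref{eq:Weitz} with $\chi^2F^\perp$ and integrating by parts gives
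\[
\int\langle D_iF,D_i(\chi^2F^\perp)\rangle+\int\chi^2|\Phi|^2|F^\perp|^2\leqslant C\int|\tau||\bD(\chi^2F^\perp)|+C\int\chi^2|F||F^\perp|^2.
\]
For the last term we used that two multiples of $\Psi$ commute. Next,
\[
D_i(F^\perp)=(D_iF)^\perp-\langle D_i\Psi,F^\perp\rangle\Psi-\langle\Psi,F\rangle D_i\Psi,
\]
and $|D\Psi|\leqslant2|F^\perp|$. Therefore $|D(F^\perp)|\leqslant|(DF)^\perp|+C|F||F^\perp|$ and
\[
\langle D_iF,D_i(F^\perp)\rangle\geqslant|(DF)^\perp|^2-C|DF||F^\perp|^2-C|F||F^\perp||(DF)^\perp|.
\]
For small $\epsilon_1$, \eqref{eq:offcore} and Young's inequality yield
\[
\int\chi^2\left(|F^\perp|^2+|(DF)^\perp|^2\right)\leqslant C\int\left(|d\chi|^2|F^\perp|^2+\chi^2|\tau|^2\right),
\]
with a universal $C$. Since $F\in L^2$, this extends to bounded Lipschitz $\chi$ with noncompact support. Take
\[
\chi=\min\left(1,(\rho-R_0)_+\right)\min(e^{\kappa\rho},M),
\]
with $M$ finite and $M\leqslant g^{-1}$. Then $\int\chi^2|\tau|^2\leqslant1$ and $|d\chi|\leqslant\kappa\chi+e^{\kappa(R_0+1)}$. For small $\kappa$ the contribution of $\kappa\chi$ is absorbed on the left. Now let $M\to g^{-1}$.
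\end{proof}

\subsection{Coulomb approximation of the longitudinal components}

Consider the real vector fields $\eta=\langle\Psi,D\Phi\rangle$ and $\beta=\langle\Psi,B\rangle$. The first is the gradient of a function of $|\Phi|$. The Bianchi identity and $\langle\Psi,[\Phi,\cdot\,]\rangle=0$ give
\begin{equation}\label{eq:divcurl}
\dv\eta=\sigma^1+\langle\Psi,\tau_4\rangle,\quad\curl\eta=0,\quad\dv\beta=\sigma^2,\quad(\curl\beta)_i=\sigma^3_i-\langle\Psi,\tau_i\rangle,
\end{equation}
where
\[
\sigma^1=\langle D_i\Psi,D_i\Phi\rangle,\qquad\sigma^2=\langle D_i\Psi,B_i\rangle,\qquad\sigma^3_i=\epsilon_{ijk}\langle D_j\Psi,B_k\rangle.
\]
The triple $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ satisfies $|\sigma|\leqslant C|F|^2$ everywhere, and $|\sigma|\leqslant C|F^\perp|^2$ on $\{\rho\geqslant R_0\}$. We truncate it by setting
\[
\bar\sigma=\sigma\one_{\{\rho\leqslant\rho_*\}},\qquad\rho_*=\max\left(R_0+1,\kappa^{-1}\log(1/g)\right)\in(0,\infty].
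\]
For a function $s$ and a vector field $J$, let
\[
\cK(s,J)(x)=\frac1{4\pi}\int\frac{s(y)(x-y)+J(y)\times(x-y)}{|x-y|^3}\,dy.
\]
Finally, put $\bar\eta=\cK(\bar\sigma^1,0)$ and $\bar\beta=\cK(\bar\sigma^2,\bar\sigma^3)$.

\begin{proposition}\label{prop:coulomb}
We have
\begin{equation}\label{eq:sources}
|\bar\sigma|\lesssim1,\qquad\int e^{2\kappa\rho}|\bar\sigma|\lesssim1,\qquad|\bar\eta|+|\bar\beta|\lesssim(1+\rho)^{-2}.
\end{equation}
If $\Omega=\B_r(x)\cap\{\rho\geqslant R\}$ with $r\geqslant1$ and $R\geqslant R_0+1$, then
\begin{align}
\int_\Omega\left(|D\Phi-\bar\eta\Psi|^2+|B-\bar\beta\Psi|^2\right)&\lesssim e^{-2\kappa R}+r^2g^2,\label{eq:approx}\\
\int_\Omega e&\lesssim R^{-1}+r^2g^2.\label{eq:neck}
\end{align}
If $g=0$, then $\bar\sigma=\sigma$, $\bar\eta=\eta$ and $\bar\beta=\beta$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:transverse} and $|F|\lesssim1$ give the first two bounds in \eqref{eq:sources}, and also $\|\sigma-\bar\sigma\|_{L^2}\lesssim g$. Splitting the kernel at a suitable radius shows that
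\begin{equation}\label{eq:kernel}
\|\cK f\|_{L^\infty}\leqslant C\|f\|_{L^1}^{1/3}\|f\|_{L^\infty}^{2/3}.
\end{equation}
So $\bar\eta$ and $\bar\beta$ are bounded, and the sources in $\B_{\rho(x)/2}(x)$ contribute $O(e^{-\kappa\rho(x)/3})$ at $x$. The remaining sources contribute $O(\rho(x)^{-2})$. This proves \eqref{eq:sources}.

By the Hardy--Littlewood--Sobolev inequality, $\cK$ maps $L^2$ to $L^6$. The field $\beta-\cK(\dv\beta,\curl\beta)$ is harmonic and lies in $L^6$, so it vanishes. The same holds for $\eta$. Hence \eqref{eq:divcurl} gives
\[
\|\eta-\bar\eta\|_{L^6}+\|\beta-\bar\beta\|_{L^6}\lesssim g.
\]
H\"older's inequality on $\B_r(x)$ now bounds the longitudinal part of \eqref{eq:approx}, and Lemma \ref{lem:transverse} bounds the transverse part. The covering of the core gives $\int_{\{\rho\geqslant R\}}(1+\rho)^{-4}\lesssim R^{-1}$, and \eqref{eq:neck} follows.
\end{proof}

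For a critical point we recover asymptotics of the kind proved in \cite{JT}, with uniform constants. The coefficient of $\eta$ turns out to be $c(u)$. This is important, because $c(u)\geqslant|k(u)|$.

\begin{corollary}\label{cor:critical}
Let $u\in\cC_\Lambda$ be a critical point with $Z(u)\subseteq\B_R$. Then
\begin{equation}\label{eq:charges}
\int\sigma=4\pi\left(c(u),k(u),0\right).
\end{equation}
With constants depending only on $\Lambda$ and $R$, we have $|F|\lesssim(1+|x|)^{-2}$, $|[\Phi,F]|\lesssim e^{-\kappa|x|/3}$ and, for $|x|\geqslant1$,
\begin{equation}\label{eq:expansion}
\eta=c(u)\frac x{|x|^3}+O(|x|^{-3}),\qquad\beta=k(u)\frac x{|x|^3}+O(|x|^{-3}).
\end{equation}
\end{corollary}

\begin{proof}
The tensor $T$ is integrable and divergence free. Testing with $\chi(x/r)x$ and letting $r\to\infty$ gives $\int T_{ii}=0$. This says that $\int|D\Phi|^2=\int|B|^2=E(u)$. We also have
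\[
|D\Phi|^2=\dv\langle\Phi,D\Phi\rangle,\qquad\langle B,D\Phi\rangle=\dv\langle\Phi,B\rangle.
\]
Near infinity the two vector fields on the right are $|\Phi|\eta$ and $|\Phi|\beta$. Since $|\Phi|\to1$ and $\eta,\beta=O(|x|^{-2})$, they have the same fluxes at infinity as $\eta$ and $\beta$. This gives the first two components of \eqref{eq:charges}. The third vanishes because $\sigma^3=\curl\beta$ is integrable and divergence free.

By \eqref{eq:sources}, $\sigma$ has an exponential moment. Expanding the kernel of $\cK$ for $|y|\leqslant|x|/2$, and using \eqref{eq:kernel} for the rest, proves \eqref{eq:expansion}. Lemma \ref{lem:transverse} and the Lipschitz bound on $|[\Phi,F]|$ give the pointwise exponential decay. The bound on $|F|$ follows.
\end{proof}

\subsection{Profiles}

\begin{lemma}[Profile decomposition]\label{lem:profiles}
Let $u_n\in\cC_\Lambda$ with $g(u_n)\to0$. After passing to a subsequence, there are $R_1>0$ and at most $\Lambda/e_0$ sequences of centers $x_n^a\in Z(u_n)$, whose mutual distances diverge, such that $Z(u_n)\subseteq\bigcup_a\B_{R_1}(x_n^a)$. Modulo gauge, $u_n(\,\cdot+x_n^a)$ converges in $C^\infty_\loc$ to a critical point $u^a$ with $E(u^a)\geqslant e_0$, called a \emph{profile}. For $R\geqslant R_0+1$,
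\begin{equation}\label{eq:profile-energy}
\limsup_{n\to\infty}\Big|\int_{\{\rho_n\leqslant R\}}e_n-\sum_aE(u^a)\Big|\lesssim R^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{eq:profile-charge}
\lim_{r\to\infty}\lim_{n\to\infty}\int_{\B_r(x_n^a)}\bar\sigma_n=4\pi\left(c(u^a),k(u^a),0\right).
\end{equation}
If $E(u_n)\to\sum_aE(u^a)$, then also $k(u_n)\to\sum_ak(u^a)$.
\end{lemma}

\begin{proof}
Cover each core by at most $\Lambda/e_0$ balls of radius $2$ centered in it. Along a subsequence, the distance between any two centers stays bounded or diverges. Keep one center from each group at bounded distance, and extract limits. They are critical since $g(u_n)\to0$, and \eqref{eq:e0} passes to the limit.

For $r>R+R_1$, the set $\{\rho_n\leqslant R\}$ lies in $\bigcup_a\B_r(x_n^a)$. By \eqref{eq:neck}, the rest of this union carries energy $\lesssim R^{-1}+r^2g(u_n)^2$. Letting $n\to\infty$ and then $r\to\infty$ gives \eqref{eq:profile-energy}. Equation \eqref{eq:profile-charge} follows from \eqref{eq:charges}, since $\rho_*\to\infty$. The last claim holds because $|\langle B,D\Phi\rangle|\leqslant e$.
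\end{proof}

\section{Compactness from a virial inequality}\label{sec:virial}

Two clusters at distance $d$ attract with a force proportional to $(c_1c_2-k_1k_2)/d^2$. We now turn this into an inequality for the stress tensor.

\begin{definition}
Let $q_0>0$. A sequence $u_n\in\cC_\Lambda$ with $g(u_n)\to0$ is \emph{$q_0$-mixed} if every profile decomposition of every subsequence satisfies $\sum_aq^+(u^a)\geqslant q_0$ and $\sum_aq^-(u^a)\geqslant q_0$.
\end{definition}

Let $y_1,\dots,y_N$ be distinct points of the closed unit ball, with $N\geqslant2$, and let $d=\frac15\min_{j\neq l}|y_j-y_l|$. Choose $\chi\in C_c^\infty(\B_{2d})$ equal to $1$ on $\B_d$. For $|z|\leqslant4$ define
\begin{equation}\label{eq:fz}
f_z(y)=\sum_{j=1}^N\chi(y-y_j)\left(|y-z|^2-|y-y_j|^2\right).
\end{equation}
On $\B_d(y_j)$, this is the affine function tangent to $|y-z|^2$ at $y_j$.

\begin{proposition}[Virial inequality]\label{prop:virial}
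There are $\epsilon\in(0,d/10]$ and $\gamma,C_*>0$, depending only on $\Lambda$, $q_0$, $\chi$ and the points $y_j$, with the following property. Let $u_n$ be $q_0$-mixed, let $\ell_n\to\infty$ and let $|z_n|\leqslant4$. Suppose that $Z(u_n)$ is contained in $\bigcup_j\B_{2\epsilon\ell_n}(\ell_ny_j)$ and meets each of these balls. Then $\varphi_n(x)=\ell_n^2f_{z_n}(x/\ell_n)$ satisfies
\begin{equation}\label{eq:virial}
\int T_{ij}(u_n)\,\partial_i\partial_j\varphi_n\leqslant-\frac\gamma{\ell_n}+C_*\ell_n^2\,g(u_n)^2\qquad\text{for all large }n.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $q_0\leqslant e_0/4\pi$. It suffices to show that every subsequence has a further subsequence satisfying \eqref{eq:virial}. So we may fix a profile decomposition in which each sequence of centers stays in one of the $N$ balls. Let $c_j$, $k_j$ and $q_j^\pm$ be the sums of $c$, $k$ and $q^\pm$ over the profiles in the $j$th ball. In this proof, $C$ may depend on $\Lambda$, $\chi$ and the $y_j$, but not on $\epsilon$.

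\emph{Step 1: some pair of clusters attracts.} Every ball contains a profile, so $q_j^++q_j^-=c_j\geqslant q_0$ for all $j$. We claim that
\begin{equation}\label{eq:pair}
\sum_{j\neq l}q_j^+q_l^-\geqslant q_0^2/N^2.
\end{equation}
Choose $j$ and $l$ with $q_j^+\geqslant q_0/N$ and $q_l^-\geqslant q_0/N$. If $j\neq l$, we are done. If $j=l$, take any $l'\neq j$. One of $q_{l'}^\pm$ is at least $q_0/2$, so $q_j^+q_{l'}^-+q_{l'}^+q_j^-\geqslant q_0^2/(2N)$.

\emph{Step 2: the Coulomb model.} Let
\[
W_c(y)=\sum_jc_j\frac{y-y_j}{|y-y_j|^3},\qquad W_k(y)=\sum_jk_j\frac{y-y_j}{|y-y_j|^3}.
\]
The tensor $S(W_c)$ is divergence free away from the $y_j$. On a small sphere of radius $r$ around $y_j$, with outer normal $\mathbf n$, write $W_c=c_jr^{-2}\mathbf n+W'$, where $W'$ is the field of the other points. Then
\[
S(W_c)\mathbf n=\tfrac12c_j^2r^{-4}\mathbf n+c_jr^{-2}W'+S(W')\mathbf n,
\]
whose integral over the sphere is $4\pi c_jW'(y_j)$. Since $\nabla f_z=2(y_j-z)$ near $y_j$, the divergence theorem gives
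\[
\int S(W_c):\nabla^2f_z=-8\pi\sum_{j\neq l}c_jc_l\frac{(y_j-z)\cdot(y_j-y_l)}{|y_j-y_l|^3}=-8\pi\sum_{j<l}\frac{c_jc_l}{|y_j-y_l|}.
\]
The same holds for $W_k$. As $c_jc_l-k_jk_l=2(q_j^+q_l^-+q_j^-q_l^+)$, \eqref{eq:pair} yields
\begin{equation}\label{eq:model}
\int\left(S(W_c)-S(W_k)\right):\nabla^2f_z=-16\pi\sum_{j\neq l}\frac{q_j^+q_l^-}{|y_j-y_l|}\leqslant-\frac{8\pi q_0^2}{N^2}\eqqcolon-3\gamma.
\end{equation}

\emph{Step 3: comparison with the model.} The Hessian of $\varphi_n$ is bounded by $C$ and supported in
\[
\Omega_n=\bigcup_j\{d\ell_n\leqslant|x-\ell_ny_j|\leqslant2d\ell_n\},
\]
where $\rho_n\geqslant d\ell_n/2$. By \eqref{eq:sources} and \eqref{eq:kernel}, the part of $\bar\sigma_n$ outside the balls $\B_{3\epsilon\ell_n}(\ell_ny_j)$ contributes $o(\ell_n^{-2})$ to $\bar\eta_n$ and $\bar\beta_n$. By \eqref{eq:sources} and \eqref{eq:profile-charge}, the integral of $\bar\sigma_n$ over the $j$th of these balls tends to $4\pi(c_j,k_j,0)$. Moving the sources in that ball to its center changes the fields on $\Omega_n$ by at most $C\epsilon\ell_n^{-2}$. Therefore
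\[
|\bar\eta_n(x)-\ell_n^{-2}W_c(x/\ell_n)|+|\bar\beta_n(x)-\ell_n^{-2}W_k(x/\ell_n)|\leqslant(C\epsilon+o(1))\ell_n^{-2}\qquad\text{on }\Omega_n.
\]
By \eqref{eq:approx}, the pair $(D\Phi,B)$ of $u_n$ differs from $\ell_n^{-2}(W_c,W_k)(\,\cdot/\ell_n)\Psi_n$ by at most
\[
(C\epsilon+o(1))\ell_n^{-1/2}+C\ell_ng(u_n)
\]
in $L^2(\Omega_n)$. The model itself has norm at most $C\ell_n^{-1/2}$ there. Since \eqref{eq:T} is quadratic and $|\Psi_n|=1$ on $\Omega_n$, \eqref{eq:model} gives
\[
\int T_{ij}(u_n)\,\partial_i\partial_j\varphi_n\leqslant\frac{-3\gamma+C\epsilon+o(1)}{\ell_n}+C\ell_n^{1/2}g(u_n)+C\ell_n^2g(u_n)^2.
\]
The middle term is at most $\gamma\ell_n^{-1}+C\gamma^{-1}\ell_n^2g(u_n)^2$. Choosing $\epsilon$ with $C\epsilon\leqslant\gamma/2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{thm:compact}]
Let $u_n$ be non-minimal critical points with $E\leqslant\Lambda$. Their cores are nonempty by Lemma \ref{lem:gap}, and we translate so that $0\in Z(u_n)$. Since $g(u_n)=0$, \eqref{eq:neck} gives $\int_{\{\rho_n\geqslant R\}}e_n\lesssim R^{-1}$. So no profile decomposition loses energy or charge. By Lemma \ref{lem:gap}, the sequence is $q_0$-mixed for some $q_0>0$.

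Suppose that $\ell_n=\diam Z(u_n)\to\infty$. Along a subsequence, $\ell_n^{-1}Z(u_n)$ converges in the Hausdorff distance to a finite set $\{y_1,\dots,y_N\}$ of diameter $1$ containing $0$. Then the left hand side of \eqref{eq:virial} vanishes by \eqref{eq:divT}, while the right hand side is negative. This contradiction shows that the diameter of the core is bounded in terms of $\Lambda$.

Corollary \ref{cor:critical} now gives the stated estimates. They make the energy densities uniformly integrable at infinity, so every $C^\infty_\loc$ limit is a strong limit. Such a limit has $q^\pm\geqslant q_0$, and thus is non-minimal.
\end{proof}

\section{Discreteness of the energy spectrum}\label{sec:discrete}

We show that the energy is constant on the critical points near a given one, in a suitable norm. We then check that the convergence in Main Theorem \ref{thm:compact} brings the sequence close in that norm.

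\subsection{Local constancy of the energy}

Fix a critical point $u\in\cC_\Lambda$. In this subsection all covariant derivatives are those of $u$, and constants may depend on $u$. For $\su(2)$-valued functions, or $4$-tuples of them, let
\[
\cH=\{\psi\in L^6:\bD\psi\in L^2\},\qquad\|\psi\|_\cH=\|\bD\psi\|_{L^2}.
\]
This is a Hilbert space in which $C_c^\infty$ is dense. Outside a large ball, $\|\psi\|_\cH$ controls $\psi^\perp$ in $L^2\cap L^6\subseteq L^3$, and $|[\psi,\psi']|\leqslant|\psi^\perp||\psi'|+|\psi||\psi'^\perp|$. Hence
\begin{equation}\label{eq:bracket}
\|[\psi,\psi']\|_{L^2}\leqslant C\|\psi\|_\cH\|\psi'\|_\cH.
\end{equation}
We also need the Banach spaces
\[
\cX=\{\psi=(\psi_1,\dots,\psi_4)\in\cH:\psi_1,\psi_2,\psi_3\in L^2\},\qquad\cY=\{\xi\in\cH:\bD\xi\in\cH\},
\]
where $\xi$ is a single $\su(2)$-valued function.

\begin{proposition}\label{prop:const}
There is $\epsilon_u>0$ such that every critical point $u+\psi$ with $\|\psi\|_\cX<\epsilon_u$ has the same energy as $u$.
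\end{proposition}

\begin{proof}
\emph{Step 1: Coulomb gauge.} The operator $\bD:\cY\to\cX$ is bounded. So is the operator $\bD^*\psi=-D_\mu\psi_\mu$ from $\cX$ to $L^2\cap\cH^*$; for $\mu=4$, this uses that $[\Phi,\psi_4]$ is transverse and lies in $L^2$. The composition $\bD^*\bD:\cY\to L^2\cap\cH^*$ is an isomorphism. Indeed, the Riesz theorem gives a unique solution $\xi\in\cH$, and two integrations by parts with cutoffs give
\[
\|\bD\bD\xi\|_{L^2}^2\leqslant C\|\bD^*\bD\xi\|_{L^2}^2+C\int\left(|F||\bD\xi|^2+|F|^2|\xi|^2\right).
\]
The last integral is at most $C\|\xi\|_\cH^2$, because $F\in L^3\cap L^\infty$.

For $\xi\in\cY$ we have $|\xi|\in W^{1,6}\subseteq L^\infty$. Together with \eqref{eq:bracket}, this shows that $\ad_\xi$ is an operator on $\cX$ of norm at most $C\|\xi\|_\cY$. Hence the gauge action
\[
(\xi,\psi)\mapsto\psi'=e^\xi\cdot(u+\psi)-u=e^{\ad_\xi}\psi-\frac{e^{\ad_\xi}-1}{\ad_\xi}\bD\xi
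\]
is an analytic map $\cY\times\cX\to\cX$. By the implicit function theorem, for small $\psi$ we can choose $\xi$ so that $\bD^*\psi'=0$ and $\|\psi'\|_\cX\leqslant C\|\psi\|_\cX$. The pair $u+\psi'$ has the same energy as $u+\psi$, and it is still critical for compactly supported variations.

\emph{Step 2: analyticity.} The curvature of $u+\psi$ is $F_{\mu\nu}+D_\mu\psi_\nu-D_\nu\psi_\mu+[\psi_\mu,\psi_\nu]$. By \eqref{eq:bracket},
\[
\cE(\psi)=E(u+\psi)+\tfrac12\|\bD^*\psi\|_{L^2}^2
\]
is a continuous polynomial on $\cH$. By density, both $0$ and $\psi'$ are critical points of $\cE$. Integration by parts shows that the quadratic part of $\cE$ is
\[
\tfrac12\|\psi\|_\cH^2+\int\langle F_{\mu\nu},[\psi_\mu,\psi_\nu]\rangle.
\]
The second term is a compact quadratic form. This follows from Rellich's theorem on a large ball, and from \eqref{eq:bracket} and $F\in L^2$ outside it. So the Hessian of $\cE$ at $0$ is Fredholm.

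By Lyapunov--Schmidt reduction, the critical points of $\cE$ near $0$ correspond, with the same critical values, to those of a real analytic function $f$ near the origin of a finite dimensional space. \L ojasiewicz's inequality \cite{Loj} states that $|f-f(0)|^{\theta}\leqslant C|\nabla f|$ near the origin, for some $\theta\in(0,1)$. Therefore $\cE(\psi')=\cE(0)$ if $\epsilon_u$ is small.
\end{proof}

\subsection{A global gauge}

\begin{lemma}\label{lem:gauge}
Let $u_n,u\in\cC_\Lambda$ be critical points of the same charge, with cores in a fixed ball, such that $u_n\to u$ in $C^\infty_\loc$. Given $\epsilon>0$, for all large $n$ the pair $u_n$ is gauge equivalent to $u+\psi_n$ with $\|\psi_n\|_\cX<\epsilon$.
\end{lemma}

\begin{proof}
Fix a large $R$, and write $D^n$ for the covariant derivative of $u_n$. The elements of $\SU(2)$ that rotate $\Psi_n(x)$ to $\Psi(x)$ form a circle bundle over $\{|x|\geqslant R-1\}$. Over $\{R-1\leqslant|x|\leqslant R+2\}$ it has a section which tends smoothly to the identity. We extend this section outwards, which is possible because the exterior retracts onto the annulus, and we cut it off inwards. After this gauge transformation, $u_n\to u$ still holds in $C^\infty(\bar\B_{R+1})$, and $\Psi_n=\Psi$ for $|x|\geqslant R$.

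On the latter set write $A_n-A=\alpha_n\Psi+w_n$, with $\alpha_n$ real and $w_n\perp\Psi$. Then $\alpha_n$ is the difference of the connections induced on the oriented plane bundle $\Psi^\perp$. Their curvatures are $\ast\beta_n+O(|D^n\Psi|^2)$ and $\ast\beta+O(|D\Psi|^2)$. Since the charges agree, Corollary \ref{cor:critical} gives $|d\alpha_n|\leqslant C|x|^{-3}$. The curvatures are gauge invariant, so $d\alpha_n\to0$ locally uniformly.

Let $\zeta$ be a smooth function equal to $0$ near $\bar\B_R$ and to $1$ outside $\B_{R+1}$. By dominated convergence, $\omega_n=d(\zeta\alpha_n)\to0$ in $L^{6/5}\cap L^2$. Hence $\alpha_n'=d^*(G*\omega_n)\to0$ in $W^{1,2}(\R^3)$, and $d\alpha_n'=\omega_n$. Write $\zeta\alpha_n-\alpha_n'=d\theta_n$, where $\theta_n$ has mean zero on $\B_{R+1}$. Then $\theta_n\to0$ in $W^{2,2}(\B_{R+1})$.

Apply the gauge transformation $\exp(\zeta\theta_n\Psi)$ to $u_n$, and call the result $u+\psi_n$. We have $\psi_n\to0$ in $W^{1,2}(\B_{R+1})$. Outside this ball, in the new gauge,
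\[
\psi_n=\left(\alpha_n'\Psi+w_n,\,(|\Phi_n|-|\Phi|)\Psi\right),\qquad w_n=[\Psi,D^n\Psi-D\Psi].
\]
Since $D\Psi=(D\Phi)^\perp/|\Phi|$, and likewise for $u_n$,
\[
|w_n|+|\bD w_n|\leqslant C(1+|\alpha_n'|)\left(|F_n^\perp|+|F^\perp|\right)+C\left(|(D^nF_n)^\perp|+|(DF)^\perp|\right).
\]
The Higgs component of $\psi_n$ lies in $L^6$, and its derivative is bounded by $|\eta_n|+|\eta|+C|F^\perp|$. Lemma \ref{lem:transverse} and \eqref{eq:expansion} now give $\limsup_n\|\psi_n\|_\cX\leqslant CR^{-1/2}$, with $C$ independent of $R$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{thm:discrete}]
Monopoles have energies in $4\pi\mathbb Z$. So if the claim fails, there are non-minimal critical points $u_n\in\cC_\Lambda$ with pairwise distinct energies. By Main Theorem \ref{thm:compact}, we may assume that they converge strongly to some $u$, with uniform quadratic decay. Then all the cores lie in a fixed ball, and the charges eventually agree. Lemma \ref{lem:gauge} and Proposition \ref{prop:const} give $E(u_n)=E(u)$ for large $n$, a contradiction.
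\end{proof}

\section{Long time behavior of the flow}\label{sec:flow}

Let $u(t)$ be a flow of charge $k\geqslant0$ with $E(u(0))\leqslant\Lambda$, and write $Z(t)=Z(u(t))$. By Lemma \ref{lem:basic}, the results of Section \ref{sec:abel} apply to $u(t)$ for all large $t$.

\subsection{The energy identity}

\begin{lemma}\label{lem:slow}
There are $t_0$ and $R_2$ such that, whenever $t,t'\geqslant t_0$ and $|t-t'|\leqslant1$, every point of $Z(t)$ is within distance $R_2$ of $Z(t')$.
\end{lemma}

\begin{proof}
Otherwise there are $t_n,t_n'\to\infty$ with $|t_n-t_n'|\leqslant1$, and points $x_n\in Z(t_n)$ with $\dist(x_n,Z(t_n'))\to\infty$. A limit of $u(t_n)(\,\cdot+x_n)$ is a critical point with $|F(0)|\geqslant\delta$. Since $\|F(t_n)-F(t_n')\|_{L^\infty}\to0$, it satisfies $|F|\leqslant\delta\leqslant\delta_0/4$ everywhere. This contradicts Lemma \ref{lem:gap}.
\end{proof}

\begin{proposition}\label{prop:identity}
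For every sequence $t_n\to\infty$, every profile decomposition of $u(t_n)$ satisfies $\sum_aE(u^a)=E_\infty$ and $\sum_ak(u^a)=k$. Moreover,
\begin{equation}\label{eq:tight}
\limsup_{t\to\infty}\int_{\{\rho\geqslant R\}}e(t)\lesssim R^{-1}\qquad\text{for all }R\geqslant R_0+1.
\end{equation}
\end{proposition}

\begin{proof}
We first show that the total energy of the profiles does not depend on the sequence. By Main Theorem \ref{thm:discrete}, the finite sums of critical values that lie in $[0,\Lambda]$ form a finite set $\Sigma$. Let $\Gamma>0$ be a lower bound for the distance between two of its points. Choose $R_*$ so that, for $R=R_*$, the left hand side of \eqref{eq:profile-energy} is always less than $\Gamma/4$. For all large $t$, the number $\int_{\{\rho\leqslant R_*\}}e(t)$ is then within $\Gamma/3$ of a unique $\Theta(t)\in\Sigma$. Along any profile decomposition, $\Theta(t_n)=\sum_aE(u^a)$ for large $n$.

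Suppose that $|t_n-t_n'|\leqslant1$, and decompose both sequences. By Lemma \ref{lem:slow} the centers correspond to each other up to bounded distances. Since $\|e(t_n)-e(t_n')\|_{L^\infty}\to0$, corresponding profiles have equal energies. It follows that $\Theta(t)=\Theta(t')$ whenever $t$ is large and $|t-t'|\leqslant1$. So $\Theta$ is eventually constant.

We compute this constant along one sequence. As $g^2$ is integrable, there are $t_n\to\infty$ with $t_ng(t_n)^2\to0$. For $L\geqslant1$, \eqref{eq:cutoff} gives
\[
\int_{\{|x|\geqslant2L\sqrt{t_n}\}}e(t_n)\leqslant\int_{\{|x|\geqslant L\sqrt{t_n}\}}e(0)+C\Lambda L^{-2}.
\]
By \eqref{eq:neck}, the energy in $\B_{2L\sqrt{t_n}}\cap\{\rho\geqslant R\}$ is $\lesssim R^{-1}+L^2t_ng(t_n)^2$. Letting $n\to\infty$ and then $L\to\infty$ proves \eqref{eq:tight} along this sequence. By \eqref{eq:profile-energy} with $R\to\infty$, the constant is $E_\infty$. All the claims now follow from Lemma \ref{lem:profiles}.
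\end{proof}

\subsection{Confinement of the core}

\begin{proposition}\label{prop:confine}
If $E_\infty>4\pi k$, then $Z(t)$ is nonempty for large $t$ and its diameter stays bounded as $t\to\infty$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:identity}, every sequence $u(t_n)$ with $t_n\to\infty$ is $q_0$-mixed, with $q_0=(E_\infty-4\pi k)/8\pi$. In particular, after increasing $t_0$, the core is nonempty for $t\geqslant t_0$. Define
\[
\ell(t)=1+\diam Z(t),\qquad V(t)=\min_{z\in\R^3}\int_{\{\rho\leqslant\ell(t)\}}|x-z|^2e(t).
\]
The minimum is attained at the barycenter, which lies in the convex hull of $\{\rho\leqslant\ell(t)\}$. By \eqref{eq:e0}, $1+V$ is comparable to $\ell^2$. By Lemma \ref{lem:slow}, both are locally bounded on $[t_0,\infty)$.

Suppose that they are unbounded. We choose times at which $V$ is almost at a record high, and show that it was much larger shortly before.

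\emph{Step 1: choice of times.} Put $s_n=t_0+n$. There are $t_n>s_n$ with
\begin{equation}\label{eq:record}
V(t_n)\geqslant n(1+V(s_n)),\qquad V(t_n)\geqslant\sup_{[s_n,t_n]}V-1.
\end{equation}
Then $\ell_n=\ell(t_n)\to\infty$ and $\ell(s_n)=o(\ell_n)$. For each $n$, place the origin at a point of $Z(t_n)$. Along a subsequence, $\ell_n^{-1}Z(t_n)$ converges in the Hausdorff distance to a set $\{y_1,\dots,y_N\}$ of diameter $1$. Let $\epsilon$, $\gamma$ and $C_*$ be given by Proposition \ref{prop:virial}.

Let $t_n'$ be the infimum of those $t\in[\max(s_n,t_n-\ell_n^3),t_n]$ for which the core lies in $\bigcup_j\B_{\epsilon\ell_n}(\ell_ny_j)$ throughout $[t,t_n]$. Apply Lemma \ref{lem:slow} backwards from $t_n$, in steps of length at most $1$. For large $n$ the balls are much more than $R_2$ apart. So, for all $t\in[t_n',t_n]$, the core lies in $\bigcup_j\B_{2\epsilon\ell_n}(\ell_ny_j)$ and meets each of these balls. In particular, $\ell_n/2\leqslant\ell(t)\leqslant2\ell_n$ on this interval, and thus $t_n'>s_n$. Using Lemma \ref{lem:slow} once more, we see that one of the following holds:
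\begin{enumerate}
\item[(i)] $t_n-t_n'=\ell_n^3$;
\item[(ii)] some point of $Z(t_n')$ has distance at least $\epsilon\ell_n-R_2$ from every $\ell_ny_j$.
\end{enumerate}

\emph{Step 2: integrating the virial inequality.} Let $\ell_nz_n$ be the minimizer in the definition of $V(t_n')$. Then $|z_n|\leqslant4$. Put $\varphi_n=\ell_n^2f_{z_n}(\,\cdot/\ell_n)$. For large $n$, inequality \eqref{eq:virial} holds for $u(t)$ at every $t\in[t_n',t_n]$, since otherwise a sequence of offending times would contradict Proposition \ref{prop:virial}. As $|\varphi_n|\leqslant C\ell_n^2$, \eqref{eq:local} gives
\begin{equation}\label{eq:decrease}
\int\varphi_ne(t_n)-\int\varphi_ne(t_n')\leqslant-\gamma\frac{t_n-t_n'}{\ell_n}+C\ell_n^2\int_{s_n}^\infty g^2=-\gamma\frac{t_n-t_n'}{\ell_n}+o(\ell_n^2).
\end{equation}

\emph{Step 3: comparison with $V$.} Let
\[
I_n(t)=\sum_j\int_{\B_{3\epsilon\ell_n}(\ell_ny_j)}|x-\ell_ny_j|^2e(t).
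\]
By \eqref{eq:fz}, on the $j$th of these balls we have $|x-\ell_nz_n|^2=\varphi_n(x)+|x-\ell_ny_j|^2$. By \eqref{eq:tight}, at the times $t_n$ and $t_n'$ all but $o(1)$ of the energy lies within distance $\sqrt{\ell_n}$ of the core. Hence $I_n(t_n)=o(\ell_n^2)$, and
\[
V(t_n')=\int\varphi_ne(t_n')+I_n(t_n')+o(\ell_n^2),\qquad V(t_n)\leqslant\int\varphi_ne(t_n)+o(\ell_n^2).
\]
Combining this with \eqref{eq:record} and \eqref{eq:decrease}, we obtain
\[
1\geqslant V(t_n')-V(t_n)\geqslant\gamma\frac{t_n-t_n'}{\ell_n}+I_n(t_n')-o(\ell_n^2).
\]
In case (i), the first term on the right is $\gamma\ell_n^2$. In case (ii), \eqref{eq:e0} gives $I_n(t_n')\geqslant e_0\epsilon^2\ell_n^2/4$. Both are impossible for large $n$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Main Theorem \ref{thm:flow}]
By \eqref{eq:Bog} we have $E_\infty\geqslant4\pi k$. Suppose first that $E_\infty>4\pi k$, and choose $x(t)\in Z(t)$ for large $t$. By Proposition \ref{prop:confine}, every profile decomposition has exactly one profile, and we may center it at $x(t_n)$. By Proposition \ref{prop:identity}, it has energy $E_\infty$ and charge $k$. So it is non-minimal and the convergence is strong. This is (b).

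Now suppose that $E_\infty=4\pi k$. Then $v=v^-\to0$ in $L^2$ by \eqref{eq:Bog}, and hence in $L^\infty$ by the Lipschitz bound. So every profile is a monopole of positive charge, and the charges add up to $k$ by Proposition \ref{prop:identity}.

Assume in addition that $v(0)\in L^p$, and put $b=3/(2p)\in(1,\frac32]$. By \eqref{eq:sub} and the maximum principle, $v(t_1)\in L^p\cap L^\infty$ for every $t_1$. Let $M(t)=\|v(t)\|_{L^\infty}$, and take $t_1$ large. Lemma \ref{lem:gap}(i), Duhamel's formula and the volume bound in \eqref{eq:Phi} give, for $t\geqslant t_1$,
\[
M(t)\leqslant C_{t_1}(1+t-t_1)^{-b}+C\int_{t_1}^t(1+t-s)^{-3/2}M(s)^2\,ds,
\]
with $C$ independent of $t_1$. The convolution of $(1+t)^{-3/2}$ with $(1+t)^{-b}$ on $[0,\infty)$ is at most a constant times $(1+t)^{-b}$. Since $\sup_{s\geqslant t_1}M(s)$ is small, the integral can be absorbed in the supremum of $(1+t-t_1)^bM(t)$ over any bounded interval. Thus $M(t)=O(t^{-b})$.

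The Bianchi identity gives
\[
\tau_i=-\epsilon_{ijk}D_jv_k+[\Phi,v_i],\qquad\tau_4=-D_iv_i.
\]
Fix $b'\in(1,b)$. Interpolating between the decay of $v$ and Lemma \ref{lem:apriori} shows that $\|\bD^j\tau\|_{L^\infty}=O(t^{-b'})$ for every $j$. These bounds are integrable in time. So $u(t)$ converges uniformly and in $C^\infty_\loc$ to a pair with $v^-=0$, and $F(t)$ converges uniformly. The limiting curvature tends to zero at infinity, so the cores eventually stay in a fixed ball. By \eqref{eq:tight} the limit has energy $4\pi k$, and hence charge $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, \emph{Collisions and phase-vortex interactions in dissipative Ginzburg--Landau dynamics}, Duke Math. J. \textbf{130} (2005), 523--614.

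\bibitem{CFL} D. R. Cheng, D. Fadel and L. Lara, \emph{$SU(2)$ Yang--Mills--Higgs functional with Higgs self-interaction on $3$-manifolds}, arXiv:2505.08076.

\bibitem{Don} S. K. Donaldson, \emph{Nahm's equations and the classification of monopoles}, Comm. Math. Phys. \textbf{96} (1984), 387--407.

\bibitem{Fad} D. Fadel, \emph{Asymptotics of finite energy monopoles on AC $3$-manifolds}, J. Geom. Anal. \textbf{33} (2023).

\bibitem{FNO} D. Fadel, \'A. Nagy and G. Oliveira, \emph{The asymptotic geometry of $\mathrm G_2$-monopoles}, Mem. Amer. Math. Soc. (2024).

\bibitem{Flo} A. Floer, \emph{The configuration space of Yang--Mills--Higgs theory on asymptotically flat manifolds}, in The Floer memorial volume, Birkh\"auser, 1995.

\bibitem{Gro} D. Groisser, \emph{Integrality of the monopole number in $\SU(2)$ Yang--Mills--Higgs theory on $\R^3$}, Comm. Math. Phys. \textbf{93} (1984), 367--378.

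\bibitem{Has} A. Hassell, \emph{The Yang--Mills--Higgs heat flow on $\R^3$}, J. Funct. Anal. \textbf{111} (1993), 431--448.

\bibitem{JT} A. Jaffe and C. Taubes, \emph{Vortices and monopoles}, Birkh\"auser, 1980.

\bibitem{JS} R. L. Jerrard and H. M. Soner, \emph{Dynamics of Ginzburg--Landau vortices}, Arch. Rational Mech. Anal. \textbf{142} (1998), 99--125.

\bibitem{KMN} H. Kozono, Y. Maeda and H. Naito, \emph{A Yang--Mills--Higgs gradient flow on $\R^3$ blowing up at infinity}, Proc. Japan Acad. Ser. A \textbf{74} (1998), no. 5.

\bibitem{Loj} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes, 1965.

\bibitem{Man} N. S. Manton, \emph{The force between 't Hooft--Polyakov monopoles}, Nuclear Phys. B \textbf{126} (1977), 525--541.

\bibitem{PPS} D. Parise, A. Pigati and D. Stern, \emph{Nonabelian Yang--Mills--Higgs and Plateau's problem in codimension three}, arXiv:2502.07756.

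\bibitem{Rade} J. R\aa de, \emph{On the Yang--Mills heat equation in two and three dimensions}, J. Reine Angew. Math. \textbf{431} (1992), 123--163.

\bibitem{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{T82} C. H. Taubes, \emph{The existence of a non-minimal solution to the $\SU(2)$ Yang--Mills--Higgs equations on $\R^3$, I and II}, Comm. Math. Phys. \textbf{86} (1982), 257--298 and 299--320.

\bibitem{T85} C. H. Taubes, \emph{Min-max theory for the Yang--Mills--Higgs equations}, Comm. Math. Phys. \textbf{97} (1985), 473--540; note and erratum, \textbf{122} (1989), 609--613.

\bibitem{Wei} B. Weinkove, \emph{Singularity formation in the Yang--Mills flow}, Calc. Var. Partial Differential Equations \textbf{19} (2004), 211--220.

\end{thebibliography}

\end{document}
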